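\documentclass{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\tr}{{\mathsf T}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mmse}{\operatorname{mmse}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Bi-Lipschitz quotient embeddings of optimal distortion\\ for all closed euclidean groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be any closed group of isometries of $\R^n$. We embed the orbit space $\R^n/G$ with distortion $O(\sqrt n)$ in a euclidean space whose dimension depends only on $n$. For finite $G$ the distortion is also $O(\sqrt{\log|G|})$. Both bounds are optimal up to a constant factor. For the action of $G$ on $\ell$-tuples of vectors we get distortion $O(n)$, independently of $\ell$. This extends Derksen's embeddings from the orthogonal and euclidean groups to all their closed subgroups, gives a sharp form of his conjecture, and closes the gap between the known upper and lower bounds for flat tori.
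\end{abstract}
\maketitle

\section{Introduction}

\subsection{Feature maps for orbit spaces}
Let $\E(n)$ be the group of isometries of $\R^n$ and let $G\subseteq \E(n)$ be a closed subgroup. If points in one $G$-orbit describe the same object, then the natural way to compare two data points is
$$
d_G(x,y)=\min_{g\in G}|gx-y|.
$$
The minimum exists, and $d_G$ induces a metric on $\R^n/G$ (see \cite[Section 2]{Der}). To use euclidean algorithms on orbits, one needs coordinates that respect this metric.

\begin{definition}
A map $\phi$ from $\R^n$ to a euclidean space or a Hilbert space is \emph{$G$-bi-Lipschitz with distortion at most $D$} if, after rescaling $\phi$, we have $d_G(x,y)\le\|\phi(x)-\phi(y)\|\le D\,d_G(x,y)$ for all $x,y$.
\end{definition}

\subsection{Earlier work}
The main theorem of \cite{Der} says that $A\mapsto\sqrt{A^\tr A}$ has distortion $\sqrt2$ for the action of $\OO(n)$ on $\ell$-tuples of vectors (see also \cite{BD}). The same paper treats $\E(n)$ and the complex analogues, and conjectures that every closed subgroup of $\E(n)$ has a bi-Lipschitz feature map. For these particular groups $\sqrt2$ is optimal, apart from trivial cases \cite{BSD}.

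As observed in \cite{BSD}, the existence of a feature map for every $G$ follows from Zolotov's embedding theorem for Alexandrov spaces \cite{Zol}, which generalizes Eriksson-Bique's theorem for discrete groups \cite{EB}. The distortion in \cite{Zol} is an unspecified function of $n$. To our knowledge no polynomial bound was known, even for all finite groups. In terms of the order of a finite group, the best general bound was $O(|G|^{5/2}\sqrt{\log |G|})$, from max filtering \cite{MQ}. For lattices of translations, Khot and Naor \cite{KN} showed that distortion $\Omega(\sqrt n)$ can be necessary. Haviv and Regev \cite{HR} achieved $O(n\sqrt{\log n})$, and Agarwal, Regev and Tang \cite{ART} achieved $O(\sqrt{n\log n})$.

\subsection{Main results}
Throughout, $C$ and $c$ denote positive absolute constants, and
$$
K=\min\{n,\ 1+\log|G|\},
$$
so that $K=n$ if $G$ is infinite.

\begin{theorem}\label{theo:main}
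For every $n$ there is an integer $m$ such that every closed subgroup $G\subseteq\E(n)$ has a map $\phi:\R^n\to\R^m$ with
$$
d_G(x,y)\le|\phi(x)-\phi(y)|\le C\sqrt K\,d_G(x,y)\qquad\text{for all }x,y\in\R^n.
$$
\end{theorem}

In the setting of \cite{Der}, where $G$ acts on the columns of an $n\times\ell$ matrix, the bound does not grow with $\ell$.

\begin{theorem}\label{theo:tuples}
For every closed subgroup $G\subseteq\E(n)$ and every $\ell$, there is a $G$-bi-Lipschitz map from $\R^{n\times\ell}$ to a finite-dimensional euclidean space with distortion at most $C\sqrt{\min\{n\ell,\ n^2,\ 1+\log|G|\}}$.
\end{theorem}

The following example, essentially due to Khot and Naor \cite{KN}, shows that neither term in $K$ can be improved.

\begin{theorem}\label{theo:lower}
For every $n\ge5$ there is a group $G\subseteq\OO(n)$ with $|G|\le2^{n/2}$ such that every $G$-bi-Lipschitz map to a Hilbert space has distortion at least $\sqrt{n/200}$.
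\end{theorem}

We do not optimize $C$ or estimate $m$, and the construction is not an efficient algorithm. We also do not know whether the term $n^2$ in Theorem~\ref{theo:tuples} is sharp.

\subsection{Applications}
Every flat torus of dimension $n$ embeds with distortion $O(\sqrt n)$, which matches the lower bound of \cite{KN}. Unlabeled clouds of $k\geq2$ points in $\R^d$ embed with distortion $O(\sqrt{k\min\{d,\log k\}})$, compared with $O(k^2)$ for the sorting embeddings of \cite{DWT}. Weighted graphs on $k$ vertices up to isomorphism embed with distortion $O(\sqrt{k\log k})$, and signals of length $k$ up to cyclic shift with distortion $O(\sqrt{\log k})$.

\subsection{The construction}
As in \cite{HR}, we blur an orbit with Gaussian noise of variance $t$ and take the square root of the density. This separates orbits at distance $C\sqrt{Kt}$. The difficulty is to combine all scales, since a direction in which $G$ does nothing is counted again at each of them. For tori, \cite{ART} solves this by compressing such directions along a filtration of the lattice.

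We use a feedback mechanism instead. We run the heat flow backwards, which is Eldan's stochastic localization \cite{Eld}, subtract a quarter of the drift, and use the square root of the law of the corrected path. (Subtracting half of the drift corresponds to the flow in \cite{KM}.) Directions that have already been seen are then damped automatically. The key result, Proposition~\ref{prop:energy}, is that this map has an absolute Lipschitz constant. Section~\ref{sec:sep} obtains an embedding in Hilbert space from it, and Section~\ref{sec:dim} makes the target finite-dimensional.

\section{Heat flow on orbits}

We write $L_g\in\OO(n)$ for the linear part of $g\in G$, and $J[v]=\langle v,Jv\rangle$ for a symmetric matrix $J$. The norm of a constant matrix is the operator norm. The letter $\xi$ denotes a standard Gaussian vector in $\R^n$, and $\gamma_t$ is the density of $\sqrt t\,\xi$.

\subsection{Smoothing a measure}\label{sec:smooth}
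Let $Y$ have a compactly supported law $\mu$ on $\R^n$, and let $Z_t=Y+B_t$ with $B$ an independent Brownian motion. Let $p_t$ be the density of $Z_t$, and put $u_t=\log p_t$ and $H_t=\nabla^2u_t$. Differentiation gives
$$
\EE[Y\mid Z_t]=Z_t+t\nabla u_t(Z_t),\qquad \Cov(Y\mid Z_t)=t+t^2H_t(Z_t).
$$
The error $\mmse_t=\EE|Y-\EE[Y\mid Z_t]|^2$ is nondecreasing in $t$ and at most $nt$. If $Y$ takes finitely many values, then $\int_0^\infty\mmse_t\,t^{-2}\,dt$ is twice the entropy of $Y$ \cite{GSV}. So if $\mu$ is supported on one $G$-orbit, then
\begin{equation}\label{eq:mmse}
\mmse_t\le2Kt,\qquad \sum_{j\in\Z}2^{-j}\mmse_{2^j}\le4\log|G|.
\end{equation}

For functions, vector fields and matrix fields, $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(p_t)$, with the Hilbert--Schmidt product on matrices. The adjoint of $\nabla$ is $\nabla^*f=-\operatorname{div}f-\langle\nabla u,f\rangle$. Two integrations by parts give Bochner's identity
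\begin{equation}\label{eq:bochner}
(\nabla^*f,\nabla^*f')=(\nabla f,(\nabla f')^\tr)-(f,Hf').
\end{equation}

Given a compactly supported probability measure $\pi$ on $G$, let $\mu_x$ be the law of $Y=gx$ with $g\sim\pi$. Fix $v\in\R^n$, let $h_t$ be the derivative of $u_t$ with respect to $x$ in the direction $v$, and let $e_t(z)=\EE[L_gv\mid Z_t=z]$. Then $p_te_t$ solves the heat equation $\partial_t=\frac12\Delta$, and
\begin{equation}\label{eq:e}
h=\nabla^*e,\qquad |e|\le|v|,\qquad \nabla e=t^{-1}\Cov(L_gv,Y\mid Z_t),\qquad \tfrac{d}{dt}\|e\|^2=-\|\nabla e\|^2.
\end{equation}

\subsection{The information matrix}
Let $V(R)$ be the left Haar measure of the compact set $G(R)=\{g\in G\mid |g0|\le R\}$. A maximal $R$-separated set of points of $G0$ in the ball of radius $R'$ gives a cover of $G(R')$ by left translates of $G(R)$. Hence
\begin{equation}\label{eq:growth}
V(R')\le(1+2R'/R)^nV(R).
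\end{equation}
Since $G(1)k^i\subseteq G(1+|i||k0|)$ for $k\in G$ and $i\in\Z$, the modular function of $G$ is trivial. So
$$
q_t(x,z)=\int_G\gamma_t(z-gx)\,dg
$$
is finite, smooth and $G$-invariant in both variables. The function $\kappa=\gamma_1/q_1(0,\cdot)$ satisfies $\int_G\kappa(gz)\,dg=1$. Define
$$
F_t(x)=2\sqrt{t\,q_t(x,\cdot)}\in L^2(\kappa\,dz),\qquad J_t(x)=DF_t(x)^*DF_t(x).
$$
The map $F_t$ is invariant. For fixed $x$ and $t$, let $\psi_v$ be the conditional expectation of $\langle v,\xi\rangle$ given the orbit of $x+\sqrt t\,\xi$.

\begin{lemma}\label{lem:F}
For $x,y,v\in\R^n$ and $k\in G$:
\begin{enumerate}
\item $\|F_t(x)\|=2\sqrt t$ and $J_t(x)[v]=\EE\psi_v^2$, so $0\le J_t(x)\le1$;
\item $\|DF_t(x)-DF_t(y)\|\le3|x-y|/\sqrt t$, so $\|J_t(x)-J_t(y)\|\le6|x-y|/\sqrt t$;
\item $J_t(kx)=L_kJ_t(x)L_k^\tr$ and $\|J_t(x)(L_k-1)\|\le3|kx-x|/\sqrt t$.
\end{enumerate}
\end{lemma}
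\begin{proof}
The measure $\gamma_t(z-gx)\kappa(z)\,dg\,dz$ has mass $1$, and under it $\xi=(g^{-1}z-x)/\sqrt t$ is a standard Gaussian vector. We have $\sqrt t\,\partial_vq_t/q_t=\EE[\langle v,\xi\rangle\mid z]$. This is an invariant function of $z$, so it equals $\psi_v$, which proves (1).

For unit vectors $v,w$ we have likewise
$$
\partial_v\partial_wF_t=\sqrt{q_t/t}\,\Big(\EE\big[\langle v,\xi\rangle\langle w,\xi\rangle-\langle v,w\rangle\bigm| z\big]-\tfrac12\psi_v\psi_w\Big),
$$
whose norm is at most $(\sqrt2+\sqrt3/2)/\sqrt t$. This proves (2). Part (3) follows from (2) and $DF_t(kx)L_k=DF_t(x)$.
\end{proof}

For $\lambda>0$ put $f_\lambda(s)=\lambda s/(1+(\lambda-1)s)$. This function is operator monotone on $[0,1]$, and its inverse is $f_{1/\lambda}$.

\begin{lemma}\label{lem:riccati}
For $\lambda\ge1$ we have $J_t(x)\ge f_\lambda(J_{\lambda t}(x))\ge J_{\lambda t}(x)$, and therefore $J_{\lambda t}(x)\le f_{1/\lambda}(J_t(x))$.
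\end{lemma}
\begin{proof}
Put $J'=J_{\lambda t}(x)$, and let $\psi'$ be the function $\psi_w$ for the time $\lambda t$. Its Hermite expansion is $\langle J'w,\xi\rangle$ plus terms of degree at least $2$, and these have squared norm $(J'-J'^2)[w]$. With $\xi'$ an independent copy of $\xi$, put
$$
\psi(\xi)=\sqrt\lambda\;\EE_{\xi'}\,\psi'\big(\lambda^{-1/2}\xi+(1-\lambda^{-1})^{1/2}\xi'\big).
$$
The heat flow preserves invariant functions, so $\psi$ is an invariant function of $x+\sqrt t\,\xi$. The term of degree $i$ has been multiplied by $\lambda^{(1-i)/2}$. By Lemma~\ref{lem:F}(1),
$$
J_t(x)[v]\ge2\EE\psi\langle v,\xi\rangle-\EE\psi^2\ge2\langle J'w,v\rangle-\big(J'^2+(J'-J'^2)/\lambda\big)[w].
$$
For $w=(J'+(1-J')/\lambda)^{-1}v$ the right-hand side is $f_\lambda(J')[v]$.
\end{proof}

We will twice use the following fact. If $J'\le J$ are within $\beta$ of orthogonal projections $P'$ and $P$ of equal rank, then
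\begin{equation}\label{eq:proj}
\|J-J'\|\le2\beta+\sqrt{2\beta}.
\end{equation}
Indeed, $P[w]\ge1-2\beta$ for unit vectors $w$ in the range of $P'$, so $\|P-P'\|=\|(1-P)P'\|\le\sqrt{2\beta}$.

Put $\rho_j=2^{j/2}$ and $\Delta_j(x)=\|J_{2^j}(x)-J_{2^{j+1}}(x)\|$. The function $\Delta_j$ is invariant and $12/\rho_j$-Lipschitz.

\begin{lemma}\label{lem:count}
For every $x$ we have $\sum_{j\in\Z}\Delta_j(x)^2\le CK$.
\end{lemma}
\begin{proof}
We have $\Delta_j^2\le\operatorname{trace}(J_{2^j}-J_{2^{j+1}})$, so the sum is at most $n$.

Now let $G$ be finite and let $\pi$ be uniform, so that $J_s[v]=s\|h_s\|^2$. Fix $t$ and put $\sigma^2=\mmse_{2t}/t$. By \eqref{eq:mmse} it suffices to show $\|J_t-J_{2t}\|\le14\sigma$, and we may assume $\sigma\le1$. For $s\in\{t,2t\}$, let $g,g'$ be conditionally independent copies of $g$ given $Z_s$. Put $k=g^{-1}g'$ and $E_s=\EE L_k$. Then $E_s$ is symmetric, $E_s[v]=\|e_s\|^2$, and $\EE|kx-x|^2=2\mmse_s$. By \eqref{eq:bochner},
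$$
J_s[v]=\|e\|^2+s(\nabla e,(\nabla e)^\tr)-s^{-1}(e,\Cov(Y\mid Z_s)e).
$$
By \eqref{eq:e} and Cauchy--Schwarz, each of the last two terms is at most $|v|^2\mmse_s/s$ in absolute value. So $\|J_s-E_s\|\le2\sigma^2$. Lemma~\ref{lem:F}(3) gives $\|J_{s'}(E_s-1)\|\le5\sigma$ for $s'\in\{t,2t\}$. Hence $J_t$ is within $7\sigma$ of $J_tJ_{2t}$, and $J_{2t}$ is within $7\sigma$ of $J_{2t}J_t=(J_tJ_{2t})^\tr$. The claim follows by transposing.
\end{proof}

\subsection{Approximating the Haar measure}
By \eqref{eq:growth} there are $R_i\ge2i$ with $V(R_i+i)/V(R_i-i)\to1$. Let $\pi_i$ be the normalized Haar measure on $G(R_i)$, and let $\mu^i_x$ be the corresponding measure on $Gx$.

\begin{lemma}\label{lem:folner}
Fix $x,v,t$ and $k\in G$, and let $i\to\infty$. Then $\mu^i_{kx}-\mu^i_x\to0$ in total variation, and the function $h_t$ belonging to $\pi_i$ satisfies $t\|h_t\|^2\to J_t(x)[v]$.
\end{lemma}
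\begin{proof}
Write $R=R_i$. The first claim holds because $G(R-|k0|)\subseteq G(R)k\subseteq G(R+|k0|)$.

For the second, write $Z_t=gw$ with $w=x+\sqrt t\,\xi$ independent of $g\sim\pi_i$. Then
$$
\sqrt t\,h_t(Z_t)=\EE[\langle v,\xi\rangle\mid Z_t]=\psi_v+\EE[\psi\mid Z_t],\qquad\text{where }\psi=\langle v,\xi\rangle-\psi_v.
$$
If $|f|\le1$, then $\int_Gf(gw)1_{|gw|\le R}\,dg$ is an invariant function of $w$, so it is orthogonal to $\psi$. The conditions $|gw|\le R$ and $|g0|\le R$ differ only on $G(R+|w|)\setminus G(R-|w|)$. Therefore
$$
|\EE\,\psi f(Z_t)|\le\EE\Big[|\psi|\,\frac{V(R+|w|)-V(R-|w|)}{V(R)}\Big],
$$
which tends to $0$ by \eqref{eq:growth} and dominated convergence. So $\EE[\psi\mid Z_t]\to0$ in $L^1$. It is bounded in $L^4$, so it tends to $0$ in $L^2$.
\end{proof}

\section{A Lipschitz map on measures}\label{sec:path}

\subsection{The corrected path}
Fix $0<\tau<T$ and a compactly supported probability measure $\mu$. For $t\in[\tau,T]$, the Hessian $H_t$ and its derivatives are bounded. So for every $\omega\in\Omega=C([\tau,T],\R^n)$ the equation
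\begin{equation}\label{eq:feedback}
Z_t=\omega_t+\frac14\int_t^T\nabla u_s(Z_s)\,ds
\end{equation}
has a unique solution $Z=Z^\mu(\omega)$. The map $\omega\mapsto Z$ is a bijection that preserves the $\sigma$-algebras $\cF_t=\sigma(\omega_s\mid s\ge t)$. Let $P_\mu$ be the measure on $\Omega$ under which $Z^\mu$ is distributed as $(Y+B_t)_t$, and put $N^\mu_t=\nabla u_t(Z^\mu_t)$.

In the reversed time $r=T-t$ there is a $P_\mu$-Brownian motion $W$ with $dZ=N^\mu dr+dW$ \cite{HP}. Hence $d\omega=\frac34N^\mu dr+dW$. This drift grows at most linearly in $\sup_{s\ge t}|\omega_s|$, so Girsanov's theorem applies \cite[Corollary 3.5.16]{KS}. The measures $P_\mu$ are all equivalent, and on $\cF_t$ we have
\begin{equation}\label{eq:girsanov}
\frac{dP_{\mu'}}{dP_\mu}=\frac{p'_T(\omega_T)}{p_T(\omega_T)}\exp\big(\mathcal M_t-\tfrac12A_t\big),\qquad A_t=\frac9{16}\int_t^T|N^{\mu'}_s-N^\mu_s|^2\,ds,
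\end{equation}
where $\mathcal M$ is a $P_\mu$-martingale in reversed time with quadratic variation $A$.

Let $\Phi_t(\mu)$ be the square root of the density of $P_\mu$ on $\cF_t$ with respect to a fixed equivalent probability measure. It is a unit vector in $L^2(\Omega)$. The Hellinger distance
$$
\cD_t(\mu,\mu')=\|\Phi_t(\mu)-\Phi_t(\mu')\|
$$
is nonincreasing in $t$. It is at least $\sup_{S\in\cF_t}|P_\mu(S)-P_{\mu'}(S)|$, and its square is at most the relative entropy on $\cF_t$.

\begin{lemma}\label{lem:hell}
Let $P$ be the minimum of the restrictions of $P_\mu$ and $P_{\mu'}$ to $\cF_t$. Then $P$ has mass at least $1-\cD_t$, and $\int A_t\,dP\le4\cD_t^2$.
\end{lemma}
\begin{proof}
The first claim is the bound on total variation. Let $\Lambda$ be the density \eqref{eq:girsanov}. Then $\EE\sqrt\Lambda=1-\cD_t^2/2$. Also $\EE\sqrt\Lambda\,e^{A_t/8}\le1$, because $\exp(\mathcal M/2-A/8)$ is a supermartingale. Subtracting gives $\EE\sqrt\Lambda\,A_t\le4\cD_t^2$. Finally $dP\le\sqrt\Lambda\,dP_\mu$.
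\end{proof}

\subsection{The energy estimate}
We let the measure depend on a parameter $\theta$ in one of two ways:
\begin{itemize}
\item[(I)] $\mu_\theta=\mu_{x+\theta v}$, for a measure $\pi$ as in Section~\ref{sec:smooth};
\item[(II)] $\mu_\theta=(1-\theta)\mu+\theta\mu'$ with $0<\theta<1$.
\end{itemize}
In both cases all derivatives of $u$ in $(t,\theta,z)$ grow at most polynomially in $z$, locally uniformly in $\theta$. This justifies the differentiations and integrations by parts below.

Put $h=\partial_\theta u$ and $I_t=\|h_t\|^2$. With $\omega$ held fixed, put $\zeta_t=\partial_\theta Z_t$ and $Q_t=\partial_\theta N_t$. By \eqref{eq:feedback},
\begin{equation}\label{eq:zeta}
Q_t=\nabla h_t(Z_t)+H_t(Z_t)\zeta_t,\qquad \zeta_t=\frac14\int_t^TQ_s\,ds.
\end{equation}
Expectations refer to $P_{\mu_\theta}$. Define
$$
S_t=I_T+\frac12\int_t^T\EE|Q_s|^2\,ds.
$$
By \eqref{eq:girsanov}, the relative entropy on $\cF_t$ between the parameters $\theta$ and $\theta'$ is asymptotic to $\frac12(\theta'-\theta)^2\big(I_T+\frac9{16}\int_t^T\EE|Q_s|^2\,ds\big)$. Hence
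\begin{equation}\label{eq:speed}
\limsup_{\theta'\to\theta}\frac{\cD_t(\mu_\theta,\mu_{\theta'})^2}{(\theta'-\theta)^2}\le S_t.
\end{equation}

\begin{proposition}\label{prop:energy}
Let $\tau\le t\le T$.
\begin{enumerate}
\item Put $\Sigma=\sum\sqrt{sI_s}$, where $s$ runs over the numbers $t,2t,4t,\dots$ that are at most $T$. Then $\EE|\zeta_t|^2\le\Sigma^2$ and $\int_t^TS_s\,ds\le2\Sigma^2$.
\item In case {\rm(I)} we have $2\EE|\zeta_t|^2+\int_t^TS_s\,ds\le12|v|^2$.
\end{enumerate}
\end{proposition}
\begin{proof}
The generator of $Z$ in reversed time is $\mathcal L=-\partial_t+\frac12\Delta+\nabla u\cdot\nabla$. Let $D=\partial_\theta+b\cdot\nabla$ with $b\in\R^n$ constant. Differentiating $\partial_tu=\frac12(\Delta u+|\nabla u|^2)$ twice gives
$$
\mathcal LD^2u=-|\nabla Du|^2.
$$
We have $\EE[-\partial_\theta^2u_t(Z_t)]=I_t$, so the case $b=0$ gives $-\frac d{dt}I_t=\|\nabla h_t\|^2$.

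Now substitute $b=\zeta_t$. Then $\nabla Du=Q$, and the gradient of $D^2u$ with respect to $b$ is $2Q$. By It\^o's formula and \eqref{eq:zeta}, we get $-\frac d{dt}\EE[-D^2u]=\EE|Q|^2-\frac12\EE|Q|^2$. At $t=T$ the expectation is $I_T$. Therefore
$$
S_t=\EE[-D^2u]=I_t-2\EE\langle\nabla h,\zeta\rangle-\EE\langle\zeta,H\zeta\rangle.
$$
It follows that $-2\frac d{dt}\EE|\zeta|^2=\EE\langle\zeta,Q\rangle=I_t-\EE\langle\nabla h,\zeta\rangle-S_t$, that is,
\begin{equation}\label{eq:energy}
2\EE|\zeta_t|^2+\int_t^TS_s\,ds=\int_t^T\big(I_s-\EE\langle\nabla h_s(Z_s),\zeta_s\rangle\big)\,ds.
\end{equation}

(1) The integrals of $I$ and of $\|\nabla h\|$ over $[s,2s]$ are at most $sI_s$ and $\sqrt{sI_s}$. Put $z^2=\sup_{s\ge t}\EE|\zeta_s|^2$. For every lower limit in $[t,T]$, the right-hand side of \eqref{eq:energy} is at most $\Sigma^2+z\Sigma$. So $2z^2\le\Sigma^2+z\Sigma$, hence $z\le\Sigma$, and both bounds follow.

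(2) Let $\bar\zeta_t(z)=\EE[\zeta_t\mid Z_t=z]$ and $\bar Q=\nabla h+H\bar\zeta$. Given $Z_t=z$, the path $(Z_s)_{s\ge t}$ is a Brownian motion started at $z$, and $\zeta$ solves the linear equation \eqref{eq:zeta} along it. So $\bar\zeta$ is smooth with derivatives of polynomial growth. The Markov property gives
$$
-\partial_t\bar\zeta=\tfrac12\Delta\bar\zeta+\tfrac14\bar Q,\qquad\bar\zeta_T=0.
$$
Since $p$ and $pe$ solve the forward heat equation, we obtain
\begin{equation}\label{eq:two}
-\tfrac d{dt}\|\bar\zeta\|^2=-\|\nabla\bar\zeta\|^2+\tfrac12(\bar\zeta,\bar Q),\qquad -\tfrac d{dt}(e,\bar\zeta)=\tfrac14(e,\bar Q).
\end{equation}
By \eqref{eq:bochner} and $h=\nabla^*e$, every vector field $f$ satisfies
\begin{equation}\label{eq:fQ}
(f,\bar Q)=(\nabla^*f,\nabla^*(e-\bar\zeta))+(\nabla f,(\nabla\bar\zeta)^\tr).
\end{equation}
Take $f=e-\bar\zeta$, for which the first term is nonnegative. With \eqref{eq:e} and \eqref{eq:two} we get
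\begin{multline*}
-\tfrac d{dt}\|e-\bar\zeta\|^2=\|\nabla e\|^2-\|\nabla\bar\zeta\|^2-\tfrac12(e-\bar\zeta,\bar Q)\\
\le\|\nabla e\|^2-\tfrac12\|\nabla\bar\zeta\|^2+\tfrac12\|\nabla e\|\|\nabla\bar\zeta\|\le\tfrac54\|\nabla e\|^2-\tfrac14\|\nabla\bar\zeta\|^2.
\end{multline*}
Now integrate, using $\|e_T\|^2+\int_t^T\|\nabla e\|^2=\|e_t\|^2\le|v|^2$. This gives
$$
\|e_t-\bar\zeta_t\|^2+\frac14\int_t^T\|\nabla\bar\zeta\|^2\le\frac54|v|^2.
$$
The integrand on the right of \eqref{eq:energy} is $(\nabla^*e,\nabla^*(e-\bar\zeta))$. By \eqref{eq:fQ} with $f=e$ and by \eqref{eq:two}, its integral is
$$
4(e_t,\bar\zeta_t)-\int_t^T(\nabla e,(\nabla\bar\zeta)^\tr)\le\big(4(1+\sqrt5/2)+\sqrt5\big)|v|^2\le12|v|^2.\qedhere
$$
\end{proof}

Integrating \eqref{eq:speed} along the family gives two consequences. In case (I),
\begin{equation}\label{eq:lip}
\int_\tau^T\cD_t(\mu_x,\mu_y)^2\,dt\le12|x-y|^2.
\end{equation}
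In case (II) we have $I_t\le\|\mu-\mu'\|_{\rm TV}/\min\{\theta,1-\theta\}$, where $\|\cdot\|_{\rm TV}$ is the total mass of $|\mu-\mu'|$. Moreover $P_{\mu_\theta}$ is continuous at $\theta=0$ and $\theta=1$, by \eqref{eq:girsanov} and dominated convergence. So part (1) gives a constant $C_{\tau,T}$, depending only on $\tau$ and $T$, with
\begin{equation}\label{eq:tv}
\int_\tau^T\cD_t(\mu,\mu')^2\,dt\le C_{\tau,T}\|\mu-\mu'\|_{\rm TV}.
\end{equation}

\section{Separating two orbits}\label{sec:sep}

Fix $\eps=10^{-2}$. Represent two distinct orbits by points $x,y$ with $|x-y|=d_G(x,y)$. We write $v=y-x$ and $d=|v|$, and let $t_0$ be the power of $2$ with $10^6d^2\le t_0<2\cdot10^6d^2$.

\begin{definition}
The pair $(x,y)$ is \emph{visible} if $J_{t_0}(x)[v]>\eps^2d^2$, and \emph{hidden} otherwise.
\end{definition}

\subsection{Visible pairs}
By Lemmas~\ref{lem:F} and~\ref{lem:riccati}, the limit $J_\infty=\lim_{t\to\infty}J_t(x)$ exists and does not depend on $x$. Moreover $\|F_t(x)-F_t(y)\|\to|J_\infty^{1/2}(x-y)|$ for all $x,y$. So the linear map $\Psi_\infty=J_\infty^{1/2}$ is invariant and $1$-Lipschitz. Put $\delta=10^{-11}$ and
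$$
w_j=\max\{\Delta_j-\delta/2,\,0\},\qquad \Psi_j=w_jF_{2^j}\qquad(j\in\Z).
$$
For vectors $U,U'$ of equal length in a Hilbert space and $a,a'\ge0$ we have
\begin{equation}\label{eq:DW}
\|aU-a'U'\|\ge\tfrac12(a+a')\|U-U'\|.
\end{equation}

\begin{proposition}\label{prop:visible}
For all $x,y$ we have $\sum_j\|\Psi_j(x)-\Psi_j(y)\|^2\le CK|x-y|^2$. If $(x,y)$ is visible, then $\|\Psi_j(x)-\Psi_j(y)\|\ge cd$, either for $j=\infty$ or for some $j$ with $\rho_j\ge d$.
\end{proposition}
\begin{proof}
Each $\Psi_j$ is $25$-Lipschitz and vanishes near every point where $\Delta_j<\delta/2$. By Lemma~\ref{lem:count}, at each point this excludes all but $CK$ values of $j$. Integrating along a segment gives the first claim.

Let $(x,y)$ be visible and $t_0=2^{j_0}$. Let $j$ be the first index $\ge j_0$ with $\Delta_j(x)\ge\delta$, or $j=\infty$ if there is none. For $j_0\le i<j$, Lemma~\ref{lem:riccati} shows that every eigenvalue $s$ of $J_{2^{i+1}}(x)$ satisfies $s(1-s)/(1+s)=f_2(s)-s\le\delta$. So this matrix is within $4\delta$ of an orthogonal projection. Consecutive projections differ by at most $9\delta$, so they have equal rank. By \eqref{eq:proj},
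$$
\|J_{t_0}(x)-J_{2^j}(x)\|\le9\delta+\sqrt{8\delta}\le\eps^2/2.
$$
Hence $J_{2^j}(x)[v]\ge\eps^2d^2/2$, which settles the case $j=\infty$. If $j$ is finite, then Lemma~\ref{lem:F}(2) gives
$$
\|F_{2^j}(x)-F_{2^j}(y)\|\ge\frac{\eps d}{\sqrt2}-\frac{3d^2}{2\sqrt{t_0}}\ge\frac{\eps d}2.
$$
Since $w_j(x)\ge\delta/2$, the claim follows from \eqref{eq:DW}.
\end{proof}

\subsection{Hidden pairs}

\begin{proposition}\label{prop:hidden}
There are invariant maps $\Phi_j$, $j\in\Z$, from $\R^n$ to Hilbert spaces such that $\|\Phi_j\|=\rho_j$ and $\sum_j\|\Phi_j(x)-\Phi_j(y)\|^2\le12|x-y|^2$ for all $x,y$. If $(x,y)$ is hidden and $j$ satisfies $400K\rho_j^2\le d^2<800K\rho_j^2$, then $\|\Phi_j(x)-\Phi_j(y)\|\ge10^{-4}\rho_j$.
\end{proposition}
\begin{proof}
Take $T=1/\tau$ a power of $2$. For $[2^j,2^{j+1}]\subseteq[\tau,T]$, consider the map
$$
x\mapsto(\Phi_t(\mu_x^i))_{2^j\le t\le2^{j+1}}\in L^2([2^j,2^{j+1}]\times\Omega).
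$$
Its values have norm $\rho_j$. By \eqref{eq:lip}, the kernels of inner products are equicontinuous. Pass to their pointwise limits along subsequences, first as $i\to\infty$ and then as $T\to\infty$. The limits are positive semidefinite kernels, and they define the maps $\Phi_j$. The upper bound follows from \eqref{eq:lip}, and invariance follows from \eqref{eq:tv} and Lemma~\ref{lem:folner}.

Let $(x,y)$ be hidden, put $t_1=2^{j+1}\le d^2/(200K)$, and fix $T$ with $\tau\le t_1/2$ and $t_0\le T$. Since $\cD_t$ is nonincreasing, it suffices to prove that $\cD=\cD_{t_1}(\mu^i_x,\mu^i_y)\ge10^{-4}$ for large $i$. Put $x_\theta=x+\theta v$, and write $Z^\theta$, $N^\theta$, $P_\theta$ for the objects belonging to $\mu^i_{x_\theta}$.

\emph{Step 1: the paths $Z^0$ and $Z^1$ are close at time $t_0$.}
Write $v=v'+v''$, where $v'$ is the component in the eigenspaces of $J_{t_0}(x)$ with eigenvalue $>1/2$. Then $|v'|\le\sqrt2\eps d$. Since $f_{1/\lambda}(s)\le2s/\lambda$ for $s\le1/2$, Lemma~\ref{lem:riccati} gives $J_{\lambda t_0}(x)[v'']\le2\eps^2d^2/\lambda$. By Lemma~\ref{lem:F}(2),
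$$
\sqrt{J_{\lambda t_0}(x_\theta)[v'']}\le(\sqrt2+0.3)\,\eps d/\sqrt\lambda\qquad(\lambda\ge1,\ 0\le\theta\le1).
$$
At the base point $x_\theta$, the derivative $\zeta$ is linear in the direction. Apply Proposition~\ref{prop:energy}(2) to $v'$, and Proposition~\ref{prop:energy}(1) with Lemma~\ref{lem:folner} to $v''$. For the direction $v$ we get
$$
\limsup_{i\to\infty}\,(\EE|\zeta_{t_0}|^2)^{1/2}\le\sqrt{12}\,\eps d+\frac{\sqrt2+0.3}{1-2^{-1/2}}\,\eps d<10\eps d,
$$
and $\EE|\zeta_{t_0}|^2\le6d^2$ for every $i$. Since $S_t$ is nonincreasing, we also have $S_{t_0}\le\frac2{t_0}\int_{t_0/2}^{t_0}S_t\,dt\le24d^2/t_0\le\eps^2$.

Let $\varphi(\theta)=\int\min\{1,|Z^\theta_{t_0}-Z^0_{t_0}|/d\}\,dP_\theta$. By \eqref{eq:speed}, the pointwise Lipschitz constant of $\varphi$ is at most $\sqrt{S_{t_0}}+\EE|\zeta_{t_0}|/d$. As $\varphi(0)=0$, Fatou's lemma gives $\varphi(1)\le11\eps$ for large $i$.

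\emph{Step 2: each path locates its orbit at time $t_1$.}
Put $Y^\theta_t=Z^\theta_t+tN^\theta_t$. Under $P_\theta$ this is the conditional mean of a point of $Gx_\theta$. So \eqref{eq:mmse} gives
$$
\int\dist(Y^\theta_t,Gx_\theta)^2\,dP_\theta\le4Kt_1\le d^2/50\qquad(t_1\le t\le2t_1).
$$
Put $\Xi^2=\int_{t_1}^T|N^1_t-N^0_t|^2\,dt$. By \eqref{eq:feedback} and Cauchy--Schwarz, the average of $|Y^1_t-Y^0_t|$ over $t\in[t_1,2t_1]$ is at most
$$
|Z^1_{t_0}-Z^0_{t_0}|+\big(\tfrac14\sqrt{t_0}+2\sqrt{t_1}\big)\Xi\le|Z^1_{t_0}-Z^0_{t_0}|+\sqrt{t_0}\,\Xi.
$$
On the other hand $d\le\dist(Y^0_t,Gx)+|Y^1_t-Y^0_t|+\dist(Y^1_t,Gy)$. So for every $\omega$,
$$
1\le\min\Big\{1,\frac{|Z^1_{t_0}-Z^0_{t_0}|}d\Big\}+\frac{\sqrt{t_0}}d\,\Xi+\frac1{t_1d}\int_{t_1}^{2t_1}\big(\dist(Y^0_t,Gx)+\dist(Y^1_t,Gy)\big)\,dt.
$$
Integrate this against the minimum $P$ of $P_0$ and $P_1$ on $\cF_{t_1}$. Lemma~\ref{lem:hell} gives $\int\Xi\,dP\le3\cD$, so
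$$
1-\cD\le11\eps+3\cdot1415\,\cD+2/\sqrt{50}.
$$
Hence $\cD\ge10^{-4}$.
\end{proof}

Together the maps $\Phi_j$, $K^{-1/2}\Psi_j$ and $\Psi_\infty$, each normalized to vanish at $0$, already give an embedding in Hilbert space with distortion $C\sqrt K$.

\section{Dimension reduction}\label{sec:dim}

In this section a quantity is called \emph{bounded} if it has an upper bound depending only on $n$.

\subsection{Locating the hidden pairs}
We show that hidden pairs occur only at a few scales near each point. The count $U_2$ below is a version of the strainers of Alexandrov geometry \cite{BGP}.

\begin{lemma}\label{lem:scales}
There are a bounded number $M'\ge1$ and at most $6K$ invariant $1$-Lipschitz functions $r_s:\R^n\to[0,\infty)$ such that every hidden pair satisfies $\eps d\le\max\{r_s(x),r_s(y)\}\le M'd$ for some $s$.
\end{lemma}
\begin{proof}
We will find a bounded $M\ge1$ and an integer $U(p,r)\in[0,5K]$, invariant in $p\in\R^n$ and nonincreasing in $r>0$, with the following property:
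\begin{itemize}
\item[$(*)$] if $(x,y)$ is hidden and $|x'-x|,|y'-y|\le\eps d$, then $U(p,d/M)>U(p,Md)$ for $p=x'$ or $p=y'$.
\end{itemize}
Given this, define $r_s(x)=\inf\{|x-p|+Mr\mid U(p,r)\le s\}$ for the integers $s\in[0,5K]$ for which the set is nonempty. For a hidden pair take $s=\min\{U(p,Md)\mid|p-x|\le2d\}$. Then $r_s(x),r_s(y)\le(M^2+3)d$. If both were less than $\eps d$, there would be $x',y'$ as in $(*)$ with $U(p,d/M)\le s\le U(p,Md)$ for $p=x'$ and $p=y'$, a contradiction.

To prove $(*)$ we rescale so that $d=1$, and rename $x',y'$ as $x,y$. With $v=y-x$, Lemma~\ref{lem:F}(2) gives
\begin{equation}\label{eq:perturbed}
0.98\le d_G(x,y)\le|v|\le1.02,\qquad J_{t_0}(y)[v]\le(4\eps)^2.
\end{equation}
Below, $o(1)$ refers to $M\to\infty$ with $n$ fixed, uniformly in everything else.

\emph{Case 1: $K=n$.} Let $U=U_1+U_2$. Here $U_1(p,r)$ is the number of eigenvalues $\ge1/2$ of $J_{r^2}(p)$, and $U_2(p,r)$ is the largest number of vectors $w_i$ with
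$$
|w_i|=d_G(p,p+w_i)=r,\qquad\langle w_i,w_{i'}\rangle\le r^2/(2n)\quad(i\ne i').
$$
Both are nonincreasing in $r$. If there are $k$ such vectors, with cosines $s_{ii'}$, then $k^2/(2n)\le\sum_{i,i'}(s_{ii'}+1)(s_{ii'}-\frac1{2n})\le2k$. So $U_2\le4n$.

Suppose $U_1(y,1/M)=U_1(y,M)$, and put $t=1/M$. By Lemma~\ref{lem:riccati}, the matrices $J_t(y)$ and $J_M(y)$ are within $1/M$ of projections of equal rank. By \eqref{eq:proj} they differ by $o(1)$. Put $a=J_M(y)v$ and $b=v-a$. Then $J_t(y)[b]=o(1)$, and $|a|\le4\eps$ for $M\ge t_0$.

Let $d_G(x,z)=M$ and $f=(d_G(\cdot,z)^2+M^2)^{1/2}$. This function is invariant and $1$-Lipschitz, and $f-|\cdot|^2/(2M)$ is concave. The smoothed function $\tilde f(p)=\EE f(p-a+\sqrt t\,\xi)$ has the same concavity property and is within $o(1)$ of $f(p-a)$. Comparing its values at $y-b$ and at $y$ gives
$$
f(x)\le f(y-a)+|\partial_b\tilde f(y)|+o(1).
$$
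We claim that $\partial_b\tilde f(y)=o(1)$. This derivative equals $t^{-1/2}\EE\langle b,\xi\rangle f(w-a)$ with $w=y+\sqrt t\,\xi$. Let $w'=kw$, $k\in G$, be a conditionally independent copy of $w$ given its orbit. Then $|ky-y|\le|w-y|+|w'-y|$, and Lemma~\ref{lem:F}(3) gives
$$
|f(w'-a)-f(w-a)|\le|L_k^\tr a-a|\le3|v||ky-y|/\sqrt M.
$$
The right-hand side is $o(\sqrt t)$ in $L^2$. Moreover $|\EE\langle b,\xi\rangle f(w'-a)|=|\EE\psi_bf(w'-a)|\le\sqrt{J_t(y)[b]}\sqrt{nt}=o(\sqrt t)$, because $\EE\psi_b=0$. This proves the claim.

We conclude that $d_G(y-a,z)^2\ge M^2-o(M)$. Let $x+w_0$ be a point of the orbit of $y-a$ nearest to $x$, so that $0.9\le|w_0|\le1.1$. Let the vectors $w_i$ realize $U_2(x,M)$. Taking $z=x+w_i$ gives $|w_i-w_0|^2\ge M^2-o(M)$, that is, $\langle w_i,w_0\rangle\le o(M)$. For large $M$ we can scale $w_0$ and all the $w_i$ to length $1/M$, and we get $U_2(x,1/M)>U_2(x,M)$.

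\emph{Case 2: $K=1+\log|G|$.} Let $G_r(p)=\{g\in G\mid|gp-p|\le r\}$ and $U(p,r)=\lfloor2\log(|G|/|G_r(p)|)\rfloor$. If $(*)$ fails, then $|G_{1/M}(p)|>\frac12|G_M(p)|$ for $p=x$ and $p=y$. For $g\in G_{M/2}(p)$, the subsets $G_{1/M}(p)$ and $gG_{1/M}(p)$ of $G_M(p)$ must meet, so $|gp-p|\le2/M$. Hence for large $M$ the set $\Gamma=G_{M/4}(y)$ is a subgroup, and it moves $x$ and $y$ by at most $2/M$.

Let $\bar y$ and $\bar v$ be the averages of $gy$ and $L_gv$ over $\Gamma$. They are within $4/M$ of $y$ and $v$. Two points of the ball $B(\bar y,M/10)$ in the same $G$-orbit differ by an element of $\Gamma$. So the function $\langle\bar v,\cdot-\bar y\rangle$ on this ball extends to an invariant function $f$ with $|f|\le M$. Then $f(y+\sqrt{t_0}\,\xi)/\sqrt{t_0}$ is within $o(1)$ of $\langle v,\xi\rangle$ in $L^2$. By Lemma~\ref{lem:F}(1) we get $J_{t_0}(y)[v]=|v|^2-o(1)$, which contradicts \eqref{eq:perturbed}.
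\end{proof}

\subsection{Overlaying the scales}
The next lemma uses the coloring method of Assouad \cite{Ass}, in a form close to the one in \cite{Zol}. Let $X=\R^n/G$, a geodesic space. Lifting to $\R^n$ shows that an $r$-separated subset of a ball of radius $r'$ in $X$ has at most $(1+2r'/r)^n$ points.

\begin{lemma}\label{lem:overlay}
For $j\in\Z$, let $\Theta_j$ be a map from $X$ to a Hilbert space and let $\mathcal P_j$ be a set of unordered pairs of distinct points. Let $L\ge1$, let $\nu,\Lambda,1/b,1/\alpha\ge1$ be bounded, and suppose:
\begin{enumerate}
\item $\|\Theta_j\|\le2\rho_j$ and $\sum_j\|\Theta_j(x)-\Theta_j(y)\|^2\le L^2d_G(x,y)^2$;
\item each point is within $b\rho_j$ of $\{\Theta_j\ne0\}$ for at most $\nu$ values of $j$;
\item pairs in $\mathcal P_j$ have $d_G(x,y)\le\Lambda\rho_j$;
\item for bounded $R$, each ball of radius $3R\rho_j$ has an orthogonal projection $\Pi$ of bounded rank with $\|\Pi(\Theta_j(x)-\Theta_j(y))\|\ge\alpha\,d_G(x,y)$ for all pairs of $\mathcal P_j$ in the ball.
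\end{enumerate}
Then there is a $2L$-Lipschitz map $\Theta:X\to\R^m$, with $m$ bounded, such that $|\Theta(x)-\Theta(y)|\ge\frac\alpha2d_G(x,y)$ for all pairs in $\bigcup_j\mathcal P_j$.
\end{lemma}
\begin{proof}
Let $R\ge\Lambda$ and an integer $q$ be large but bounded. For each $j$ choose a maximal $R\rho_j$-separated set $\{c_{ji}\}_i$. Normalize the functions $\max\{2-d_G(\cdot,c_{ji})/(R\rho_j),0\}$ to get functions $\theta_{ji}$ with $\sum_i\theta_{ji}^2=1$. At most $5^n$ of them are nonzero at any point, and $(\theta_{ji})_i$ is an $A/(R\rho_j)$-Lipschitz map to $\ell^2$, where $A$ depends only on $n$. Let $\Pi_{ji}$ be the projection for $B(c_{ji},3R\rho_j)$, with its range placed isometrically in a fixed $\R^k$ of bounded dimension. Define the \emph{pieces} $\Theta_{ji}=\theta_{ji}\Pi_{ji}\Theta_j$. By (1) and (2), their orthogonal sum has Lipschitz constant at most $L+2A\sqrt\nu/R\le2L$.

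Let $O_{ji}$ be the open $b\rho_j/2$-neighborhood of $\{\theta_{ji}\Theta_j\ne0\}$. Say that $(j,i)$ conflicts with a different index $(j',i')$, where $j'\ge j$, if $\dist(O_{ji},O_{j'i'})\le\Lambda\rho_j$. The $2\Lambda\rho_j$-neighborhood of $O_{ji}$ is covered by a bounded number of balls of radius $b\rho_j/2$. By (2), each of them meets at most $7^n\nu$ sets $O_{j'i'}$ with $j'\ge j$. So every index has a bounded number of such conflicts. Greedy coloring in order of decreasing $j$, together with compactness, gives a coloring with a bounded number of colors in which conflicting indices get different colors. Refine the colors by the residue of $j$ modulo $q$.

Sets $O_{ji}$ of one color are disjoint. Let $\Theta$ have one block of $k$ coordinates for each color, equal to the sum of the pieces of that color. If we keep only finitely many pieces, then near any point the nonzero ones have different colors. So the resulting map is locally $2L$-Lipschitz, hence $2L$-Lipschitz. The same holds for the pointwise limit $\Theta$.

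Let $\{x,y\}\in\mathcal P_j$ and $d=d_G(x,y)$. By (4) we may assume $\Theta_j(x)\ne0$. The indices $i$ with $\theta_{ji}(x)\ne0$ have different colors. Summing over them, (4) gives
$$
\Big(\sum_i|\Theta_{ji}(x)-\Theta_{ji}(y)|^2\Big)^{1/2}\ge\alpha d-2Ad/R.
$$
In the block of $(j,i)$, the difference $\Theta(x)-\Theta(y)$ equals $\Theta_{ji}(x)-\Theta_{ji}(y)$ unless $y\in O_{j'i'}$ for another index of the same color. In that case $y\notin O_{ji}$, so $d\ge b\rho_j/2$. Also $j'\le j-q$, since otherwise (3) gives a conflict. The error in this block is then at most $2\rho_{j'}\le4\cdot2^{-q/2}d/b$. For large $R$ and $q$ the total loss is at most $\alpha d/2$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
We apply Lemma~\ref{lem:overlay} twice.

First take $\Theta_j=\Psi_j$, and let $\mathcal P_j$ consist of the visible pairs with $\rho_j\ge d$ that $\Psi_j$ separates as in Proposition~\ref{prop:visible}. Conditions (1) and (3) hold with $L=C\sqrt K$ and $\Lambda=1$. Within distance $\delta\rho_j/48$ of $\{w_j\ne0\}$ we have $\Delta_j\ge\delta/4$, so (2) follows from Lemma~\ref{lem:count}. For (4), write $F=F_{2^j}$ and take a $\beta\rho_j$-net in a euclidean ball of radius $(3R+1)\rho_j$ around a lift of the center. Project onto the span of $F(p)$ and the range of $DF(p)$, for all $p$ in the net. We have
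$$
\Psi_j(x)-\Psi_j(y)=(w_j(x)-w_j(y))F(x)+w_j(y)(F(x)-F(y)),
$$
and by Lemma~\ref{lem:F} this vector is within $15\beta d$ of the span. So for a small absolute $\beta$, (4) holds with an absolute constant $\alpha$. Call the resulting map $\Theta'$.

Next let $\eta$ be the piecewise linear function that is $1$ on $[1/5,29M']$, is $0$ outside $(1/10,58M')$, and is linear on the two intervals in between. Put
$$
\chi_j=\max_s\,\eta\big(r_s/(\sqrt K\rho_j)\big),\qquad\Theta_j=\chi_j\Phi_j.
$$
For a given point and a given $s$, the argument of $\eta$ lies in the two sloped intervals for at most $6$ values of $j$, and the slopes are at most $10$. There are at most $6K$ values of $s$. So the squares of the local Lipschitz constants of the functions $\rho_j\chi_j$ have sum at most $6K\cdot6\cdot100/K$. With Proposition~\ref{prop:hidden}, this gives (1) with an absolute constant $L$. Within distance $\rho_j/20$ of $\{\chi_j\ne0\}$, some $r_s/(\sqrt K\rho_j)$ lies in $[1/20,59M']$, which gives (2).

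Let $\mathcal P_j$ consist of the hidden pairs with $400K\rho_j^2\le d^2<800K\rho_j^2$, so that (3) holds. For such a pair, Lemma~\ref{lem:scales} gives $\chi_j(x)=1$ or $\chi_j(y)=1$. Then \eqref{eq:DW} and Proposition~\ref{prop:hidden} give $\|\Theta_j(x)-\Theta_j(y)\|\ge c\rho_j$. Projecting onto the span of the values of $\Theta_j$ on a $\beta\rho_j$-net, with a small absolute $\beta$, gives (4) with $\alpha=c/\sqrt K$. Call the resulting map $\Theta''$.

The map $(\Psi_\infty,K^{-1/2}\Theta',\Theta'')$ is invariant and $C$-Lipschitz, and its target has bounded dimension. It separates every visible pair and every hidden pair by at least $cd/\sqrt K$. A multiple of it is the required $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:tuples}]
Theorem~\ref{theo:main} in dimension $n\ell$ gives the first and third bounds. For the second we use Anderson's polarization argument \cite{And}, adapted to allow translations and to keep the target finite-dimensional.

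After an orthogonal change of basis in $\R^\ell$, a tuple is a pair $(a,A)\in\R^n\times\R^{n\times(\ell-1)}$, and $g$ acts by $(L_ga+\sqrt\ell\,g0,\ L_gA)$. Put $k=50n$. Theorem~\ref{theo:main} gives a map $\phi_0$ of distortion $Cn$ for the action on $\R^n\times\R^{n\times k}$ defined by the same formula. We may assume $\ell>2n$.

Let $\Gamma$ be an $(\ell-1)\times k$ matrix with independent centered Gaussian entries of variance $1/k$, so that $\EE\,\Gamma\Gamma^\tr=1$. For a fixed $2n$-dimensional space of row vectors, with probability at least $0.8$ we have $|w\Gamma|\ge|w|/2$ on the whole space \cite[Theorem II.13]{DS}. Also $\|\Gamma\|\le B$ with probability at least $0.9$, for some $B$. Apply the law of large numbers to a finite $1/(4B)$-net in the Grassmannian. We get $\Gamma_1,\dots,\Gamma_r$ with $\frac1r\sum_i\Gamma_i\Gamma_i^\tr\le2$, such that on every $2n$-dimensional space at least half of them satisfy $|w\Gamma_i|\ge|w|/4$.

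Define $\phi(a,A)=r^{-1/2}(\phi_0(a,A\Gamma_i))_{i=1}^r$, and compare two tuples $(a,A)$ and $(a',A')$. Using an optimal $g$ shows that the mean of the squared orbit distances between $(a,A\Gamma_i)$ and $(a',A'\Gamma_i)$ is at most $2d_G^2$. The rows of $L_gA-A'$ lie in a $2n$-dimensional space that does not depend on $g$, so this mean is at least $d_G^2/32$. The distortion of $\phi$ is therefore at most $8$ times that of $\phi_0$.
\end{proof}

\section{Groups of sign changes}

We finish with the example showing that Theorem~\ref{theo:main} is sharp. It is the quotient of a cube by a code, as in \cite{KN}.

\begin{proof}[Proof of Theorem~\ref{theo:lower}]
Let $\mathcal C\subseteq\F_2^n$ be a maximal linear code whose nonzero words have weight greater than $n/10$. The Hamming balls of radius $n/10$ around its words cover $\F_2^n$, and each has at most $2^{n/2}$ points. So $|\mathcal C|\ge2^{n/2}$. Let $G$ be the dual code, acting on $\R^n$ by changes of sign. Then $|G|\le2^{n/2}$.

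Suppose $d_G(x,y)\le\|\phi(x)-\phi(y)\|\le D\,d_G(x,y)$, and restrict $\phi$ to $\{\pm1\}^n$. By invariance, its Fourier--Walsh coefficients $\hat\phi(S)$ vanish unless $S\in\mathcal C$. Let $x,y$ be independent uniform points of the cube, and let $x^{(i)}$ be $x$ with the $i$-th sign changed. Then
$$
4nD^2\ge\sum_i\EE\|\phi(x)-\phi(x^{(i)})\|^2=4\sum_S|S|\,\|\hat\phi(S)\|^2\ge\frac n5\,\EE\|\phi(x)-\phi(y)\|^2.
$$
At most $2^{n/2}\cdot2^{0.29n}\le2^{n-1}$ points of the cube are within Hamming distance $n/20$ of $Gx$. So $d_G(x,y)^2\ge n/5$ with probability at least $1/2$. Hence $4nD^2\ge n^2/50$, that is, $D^2\ge n/200$.
\end{proof}

\end{document}
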